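\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\epsilon}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}

\title{Generalized dimensions of random SRB measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} {\small We compute the generalized dimensions $D_q$ of the sample measures of chaotic random diffeomorphisms, with moments averaged over the noise. For nondegenerate noise and every real $q>1$, $D_q$ is the positive root of a pressure function built from the singular values of the derivative. This holds in all dimensions, for noise of any size, and without uniform hyperbolicity. On surfaces it holds for $0<q<1$ as well. The Kaplan--Yorke dimension is the limit $q\downarrow1$. For compressible Kraichnan flows we obtain the multifractal spectrum predicted by Bec, Gaw\k{e}dzki and Horvai, including its phase transition.}

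\vskip .4in
A cloud of particles carried by one realization of a random dynamical system settles on a random measure $\mu_\omega$, the sample measure. If the stationary measure has a density and some Lyapunov exponent is positive, sample measures are SRB measures. This was proved by Ledrappier and Young \cite{LY1}, and geometrically by Blumenthal and Young \cite{BY}. The SRB property says that mass is spread smoothly along unstable manifolds. In a dissipative system it is spread very unevenly across them, and this paper determines how unevenly.

\bigskip\noindent{\bf The expected picture}

\smallskip
Clustering is usually measured by the generalized dimensions $D_q$, defined by
\[
\E\sum_Q\mu_\omega(Q)^q\approx r^{(q-1)D_q},
\]
where $Q$ runs over a grid of boxes of side $r$. For integer $q$, the left side is the probability that $q$ particles driven by the same noise are found in one box.

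Here is a heuristic for $D_q$. Pull a box back by $n$ steps. To first order it becomes an ellipsoid with semi-axes $r/\sigma_i$, where $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values of the derivative. If the axes are cut off at length one, its volume is $\min_s r^s/\phi^s$, where $\phi^s$ is the product of the $s$ largest singular values, interpolated for fractional $s$. The measure at time $-n$ is independent of this ellipsoid and is smooth on average. One therefore expects the mass of the box to be the largest of these volumes, and $D_q$ to be the value of $s$ at which $\E(\phi^s)^{1-q}$ neither grows nor decays exponentially in $n$.

Formulas of this type were proposed by Grassberger, Badii and Politi \cite{GBP} for deterministic attractors, and by Romeiras, Grebogi and Ott \cite{RGO} for random maps. Bec, Gaw\k{e}dzki and Horvai \cite{BGH} derived the averaged version heuristically for planar flows. They evaluated it for the Kraichnan model and predicted that $(q-1)D_q$ is constant beyond a critical order.

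\bigskip\noindent{\bf Rigorous results}

\smallskip
Two cases are known. The case $q=1$ is the Kaplan--Yorke formula, proved for random diffeomorphisms by Ledrappier and Young \cite{LY2}. The case $q=2$ was treated by Le Jan \cite{LJ} for isotropic flows, and by Baxendale and Stroock \cite{BS} for nondegenerate stochastic flows, with asymptotics sharper than ours. We know of no rigorous result for other orders in this setting. Recent work on the regularity and dimension of stationary measures, such as \cite{BEFR,Mu}, concerns the average $\E\mu_\omega$, which here has a bounded density.

The closest analogues are for self-affine measures. Falconer proved the corresponding formula for $1<q\le2$ and almost every choice of translations \cite{F1}, and for all $q>1$ when every cylinder receives its own independent translation \cite{F2}; see also Barral and Feng \cite{BF}.

\bigskip\noindent{\bf Main Result (informal version).} {\it Consider i.i.d.\ smooth diffeomorphisms of a compact manifold, with nondegenerate noise and a positive Lyapunov exponent. For every $q>1$, the dimension $D_q$ exists and is the positive root $s$ of
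\[
\lim_{n\to\infty}\frac1n\log\E\,\phi^s(Df^n)^{1-q}=0 .
\]
On surfaces this is true for $0<q<1$ too.}

\bigskip
The heuristic has two weak points. Without invariant cones, a pulled-back box folds and is not an ellipsoid. Moreover, for $q>2$ one must control many particles at once, and they are all driven by the same noise.

We address both by sorting particles according to the derivative along their own past orbits. Within each class, particles can be integrated out one at a time, each at the last moment when it was far from all the others. Using the noise at a time of separation is the transversality idea of \cite{LY2,F1}. What happens after that time is controlled by Yomdin's theorem, which needs no hyperbolicity.

Two questions are left open. We do not determine the almost sure exponent of $\sum_Q\mu_\omega(Q)^q$, which may differ from the averaged one. For $q<1$, we treat only systems whose Kaplan--Yorke dimension exceeds $\dim M-1$.

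\section{Setting and statement of results}

Let $M$ be a compact $C^\infty$ manifold of dimension $d$ without boundary. The metric will not matter, so we embed $M$ in some $\R^m$ and use the induced one. Let $\omega=(f_n)_{n\in\Z}$ be an i.i.d.\ sequence of $C^\infty$ diffeomorphisms of $M$, and let $\theta$ be the shift. We write $f_{a,b}=f_b\circ\cdots\circ f_{a+1}$ and $f^n=f_{0,n}$. Fix an ergodic stationary measure $\mu$. The following is standard \cite{Ar}.

\begin{lem}\label{sample}
The weak limit $\mu_\omega=\lim_n(f_{-n,0})_*\mu$ exists almost surely. It depends only on $(f_n)_{n\le0}$, and satisfies $(f_1)_*\mu_\omega=\mu_{\theta\omega}$ and $\E\mu_\omega=\mu$.
\end{lem}

We use three hypotheses. In the second, $K\ge2$ is an integer.

\begin{itemize}
\item[(H1)] For every $\ell$, the norms $\|f_1^{\pm1}\|_{C^\ell}$ have finite moments of all orders.
\item[(H2)$_K$] For all $\delta>0$ and $J\ge1$ there is $C$ with the following property. Suppose $x^1,\dots,x^{K-1},y\in M$ and $|y-x^i|\ge\delta$ for all $i$. Then the conditional law of $f_1y$, given the $1$-jets $(f_1x^i,D_{x^i}f_1)$, has a density whose essential supremum $\Lambda$ satisfies $\E\Lambda^J\le C$.
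\item[(H3)] For $x\in M$ and a hyperplane $H\subset T_xM$, the law of $(f_1x,D_xf_1H)$ in the bundle of tangent hyperplanes has a density, bounded uniformly in $x$ and $H$.
\end{itemize}

The points $x^i$ need not be distinct, so (H2)$_K$ gets stronger as $K$ grows. These hypotheses hold for arbitrarily small perturbations of any diffeomorphism, and for stochastic flows with enough forced modes.

\begin{prop}\label{examples}
Conditions {\rm(H1)}, {\rm(H2)}$_K$ and {\rm(H3)} hold in the following cases.
\begin{itemize}
\item[(a)] $f_1=\Pi\circ(g+V)$. Here $g$ is any $C^\infty$ diffeomorphism of $M$, $\Pi$ is the nearest-point projection onto $M$, and $V:\R^m\to\R^m$ is a random polynomial of degree at most $2K-2$. Its coefficient vector has a $C^1$ density $\varrho$, supported in a sufficiently small ball about $0$, with $\int|\nabla\log\varrho|^J\varrho<\infty$ for all $J$.
\item[(b)] $f_1$ is the time-one map of $dx=v_0(x)\,dt+\sum_{j\ge1}v_j(x)\circ dW^j$ on $\T^d$. Here $\sum_j\|v_j\|_{C^\ell}^2<\infty$ for all $\ell$, and the span of the $v_j$, $j\ge1$, contains all trigonometric polynomial vector fields of degree at most $K-1$ in each variable.
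\end{itemize}
\end{prop}

Let $\sigma_1\ge\dots\ge\sigma_d$ be the singular values of a linear map $A$, and let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents of $\mu$. For $0\le k\le s\le k+1\le d$ with $k$ an integer, put
\[
\phi^s(A)=\sigma_1\cdots\sigma_k\,\sigma_{k+1}^{s-k},\qquad
\chi(s)=\lambda_1+\dots+\lambda_k+(s-k)\lambda_{k+1}.
\]
The Kaplan--Yorke dimension is $D_{KY}=\max\{s:\chi(s)\ge0\}$. For $q>0$, $q\ne1$, define the \emph{pressure}
\[
P_q(s)=\lim_{n\to\infty}\frac1n\log\E\int\phi^s(D_xf^n)^{1-q}\,d\mu(x).
\]
For dyadic $r\le1$, let $\Dc_r$ be the grid of half-open cubes of side $r$ in $\R^m$, and put
\[
S_q(\nu,r)=\sum_{Q\in\Dc_r}\nu(Q)^q,\qquad Z_q(r)=\E\,S_q(\mu_\omega,r).
\]
By the ergodic theorem, $Z_q(r)$ is also the time average of $S_q$ along almost every single realization.

\bigskip\noindent{\bf Main Theorem.} {\it Assume {\rm(H1)}, {\rm(H2)}$_K$ and $\lambda_1>0$. Suppose that either

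{\rm1.} $1<q\le K$, or

{\rm2.} $0<q<1$, {\rm(H3)} holds, and $\lambda_1+\dots+\lambda_{d-1}>0$.

\noindent Then $P_q$ exists and has exactly one zero $D_q$ in $(0,d]$, and}
\[
\lim_{r\to0}\frac{\log Z_q(r)}{(q-1)\log r}=D_q .
\]

When $d=2$, the condition on the exponents in Case 2 is just $\lambda_1>0$. A density for $\mu$, which suffices for the SRB property, would not suffice here. For a product of two independent systems the generalized dimensions add, while Kaplan--Yorke dimensions in general do not.

\bigskip\noindent{\bf Corollary A.} {\it In Case 1, $D_q\to D_{KY}$ as $q\downarrow1$. If $D_{q_0}\le1$ for some $q_0\in(1,K]$, then $(q-1)D_q$ is constant on $[q_0,K]$.}

\bigskip
By a \emph{planar Kraichnan flow} of compressibility $\wp$ we mean the flow on $\T^2$ of a centered Gaussian velocity field, white in time, with spatial covariance
\[
a_0I+\sum_{k\in\Z^2\setminus0}a_k\big[\wp\,\hat k\otimes\hat k+(1-\wp)\,\hat k^\perp\otimes\hat k^\perp\big]\cos2\pi k\cdot(x-y),\qquad \hat k=k/|k| .
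\]
The weights $a_k=a_{-k}>0$ decay rapidly, and $\sum a_k|k|^2e^{ij\arg k}=0$ for $j=2,4$. The last condition makes the velocity gradient isotropic. The next result is the formula of \cite{BGH}.

\bigskip\noindent{\bf Corollary B.} {\it For a planar Kraichnan flow with $0<\wp<\frac12$, and all $q>0$, $q\neq1$, we have $(q-1)D_q=\zeta(\min\{q-1,p_c\})$, where}
\[
\zeta(p)=\frac{2p+\sqrt{(1+2\wp)^2-8\wp p^2}}{1+2\wp}-1,\qquad
p_c=\begin{cases}\frac12\sqrt{1+\frac1{2\wp}}&\text{if }\wp\le\frac16,\\[4pt]
\frac{2-4\wp}{1+2\wp}&\text{if }\wp\ge\frac16.\end{cases}
\]

Section 2 studies the pressure and states the Main Proposition, which is proved in Section 3. Sections 4 and 5 bound the dimension from below and from above. Section 6 treats the examples.

\bigskip\noindent{\it Notation.}
\begin{itemize}
\item[--] $p=q-1$ throughout. When $q<1$ we also write $\beta=1-q$.
\item[--] $w_n(x)=\phi^s(D_xf^n)^{-p}$ and $h_n(x)=\E\,w_n(x)$.
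\item[--] $\Gamma_i=\max\{\|Df_i\|_\infty,\|Df_i^{-1}\|_\infty\}\ge1$, and $\E[X;\Ac]=\E[X\mathbf 1_\Ac]$.
\end{itemize}

\section{Preliminaries and Main Proposition}

The hypotheses of the Main Theorem are in force in Sections 2--5.

\subsection{Box sums}

Let $\underline D_q$ and $\overline D_q$ be the lower and upper limits of $\log Z_q(r)/(p\log r)$. Since $M$ meets $O(r^{-d})$ cubes, H\"older's inequality gives $\overline D_q\le d$.

A ball of radius $r$ meets boundedly many cubes of $\Dc_r$, and each such cube splits into boundedly many sets of diameter less than $r$. Hence, for $q>1$,
\begin{equation}\label{balls}
S_q(\nu,r)\asymp\int\nu(B(x,r))^{q-1}\,d\nu(x).
\end{equation}
By Lemma \ref{sample}, $(f_{-T,0})_*\mu(Q)$ is the conditional expectation of $\mu_\omega(Q)$ given $f_{-T+1},\dots,f_0$. Martingale convergence therefore gives
\begin{equation}\label{finite}
Z_q(r)=\lim_{T\to\infty}\E\,S_q(f^T_*\mu,r).
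\end{equation}

\subsection{The one-point motion}

Taking expectations in (H2)$_K$, with the $x^i$ far from $y$, shows that $f_1y$ has a density bounded by a constant $C_0$ independent of $y$. The same bound then holds for $\mu$. Put
\[
M_0=\{d\mu/d\Leb>0\},\qquad M_*=\{x:\P(f_1x\in M_0)=1\}.
\]
By stationarity $\mu(M_*)=1$. For $x\in M_*$, the law of $f_1x$ is absolutely continuous with respect to $\mu$. In particular, orbits starting in $M_*$ almost surely stay there.

\begin{lem}\label{doeblin}
The averages $\frac1n\sum_{i=1}^n\operatorname{Law}(f^ix)$ converge to $\mu$ in total variation, uniformly in $x\in M_*$.
\end{lem}

\begin{proof}
Take any $x_n\in M_*$, and let $\varrho_n$ be the density of the $n$th average started at $x_n$. Then $\varrho_n\le C_0$, $\varrho_n$ vanishes off $M_0$, and the transition operator moves $\varrho_n$ by at most $C_0/n$. This operator is Hilbert--Schmidt on $L^2(\Leb)$, so $(\varrho_n)$ is precompact in $L^2$. Any limit point is a stationary density vanishing off $M_0$. By ergodicity it is the density of $\mu$.
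\end{proof}

\subsection{The pressure}

We use two standard properties of $\phi^s$. It is submultiplicative. Also, composing on either side with a derivative of $f_i$ changes it by a factor of at most $\Gamma_i^d$, and so changes $w_n$ by a factor of at most $\gamma_i=\Gamma_i^{d|p|}$.

\begin{lem}\label{harnack}
Fix $q$ and $s$, and let $H_n=\sup_{M_*}h_n$. Then $H_{n+1}\asymp H_n$ and $\inf_{M_*}h_n\asymp H_n$, uniformly in $n$. The limit $P_q(s)$ exists and equals $\lim\frac1n\log H_n$.
\end{lem}

\begin{proof}
Removing the last map, which is independent of the others, gives $h_{n+1}\asymp h_n$. Removing the first gives, for $x\in M_*$,
\[
h_{n+1}(x)\le\E[\gamma_1h_n(f_1x)]\le C\Big(\int_{M_0}h_n^2\,d\Leb\Big)^{1/2}.
\]
So $u=h_n/H_n$ satisfies $\int_{M_0}u^2\,d\Leb\ge c$. On $M_0$ we have $u\le1$ a.e.\ and $\Leb\ll\mu$. Hence $\int u\,d\mu\ge c_1$, with $c_1>0$ independent of $n$.

By Lemma \ref{doeblin} there is $n_1$, independent of $n$, such that each $x\in M_*$ has an $i\le n_1$ with $\E u(f^ix)\ge c_1/2$. By Cauchy--Schwarz,
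\[
h_{n+i}(x)\ge H_n\,\E\frac{u(f^ix)}{\gamma_1\cdots\gamma_i}\ge H_n\frac{(\E u(f^ix))^2}{\E[\gamma_1\cdots\gamma_i]}\ge cH_n .
\]
Since $h_n\asymp h_{n+i}$, this proves $\inf_{M_*}h_n\asymp H_n$.

Finally, $\inf_{M_*}h_n$ is supermultiplicative if $q>1$, and $H_n$ is submultiplicative if $q<1$. Both lie between $C^{-n}$ and $C^n$, so the limit exists.
\end{proof}

Call a block $(f_1,\dots,f_N)$ \emph{tame} if $\Gamma_1\cdots\Gamma_N\le2^{bN}$ and $\|(f^N)^{\pm1}\|_{C^2}\le R$. Since $w_N\le\gamma_1\cdots\gamma_N$, Markov's inequality and (H1) give an integer $b$ independent of $N$, and a number $R=R(N)$, such that
\begin{equation}\label{tame}
\E[w_N(x);\ \text{not tame}]\le1\qquad\text{for all }x.
\end{equation}

The next lemma follows from the theory of Furstenberg and Kifer. It is proved in the Appendix.

\begin{lem}\label{small}
Let $j\in\{1,\dots,d\}$ and $\e>0$. For all sufficiently small $\alpha>0$,
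\[
\E\int\phi^j(D_xf^n)^{-\alpha}\,d\mu(x)\le Ce^{-n\alpha(\chi(j)-\e)} .
\]
If {\rm(H3)} holds and $j=d-1$, the same bound holds for $\E|(\wedge^jD_xf^n)\xi|^{-\alpha}$, uniformly in $x\in M_*$ and in unit vectors $\xi$.
\end{lem}

\begin{lem}\label{zero}
$P_q$ has exactly one zero $D_q$ in $(0,d]$. The product $pP_q(s)$ is negative for $0<s<D_q$ and positive for $D_q<s\le d$. In Case 2, $D_q>d-1$.
\end{lem}

\begin{proof}
On each interval $[k,k+1]$, $\log\phi^s$ is affine in $s$. So $P_q$ is there the restriction of a finite convex function on $\R$, and in particular it is continuous. Jensen's inequality gives
\begin{equation}\label{jensen}
P_q(s)\ge-p\,\chi(s).
\end{equation}
Also $\E\int|\det D_xf^n|\,d\mu\le C_0\Leb(M)$, whence $\chi(d)\le0$.

In Case 1, $P_q$ is convex on all of $[0,d]$, because $\log\phi^s$ is concave in $s$. We have $P_q(0)=0$, and $P_q(d)\ge0$ by \eqref{jensen}. Lemma \ref{small} with $j=1$ shows that $P_q(s)<0$ for small $s>0$. The claim follows.

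In Case 2, \eqref{jensen} gives $P_q>0$ on $(0,D_{KY})$, and $D_{KY}>d-1$. The bound on the determinant gives $P_q(d)\le0$. If $\chi(d)=0$, then $D_{KY}=d$ and we are done. If $\chi(d)<0$, Lemma \ref{doeblin} gives $N$ with $\sup_{M_*}\E\log|\det D_xf^N|<0$. Then all small positive moments of $|\det Df^n|$ decay exponentially. Interpolating with the bounded first moment, we get $P_q(d)<0$. Convexity on $[d-1,d]$ finishes the proof.
\end{proof}

\subsection{Main proposition and proof of Main Theorem}

Let $x^1,\dots,x^k,y$ be independent points with law $\mu$, independent of the maps. Write $x^i_n=f^nx^i$ and $y_n=f^ny$. The following estimate removes the particle $y$ at a cost that does not depend on what the others do.

\begin{prop}[Main Proposition]\label{main}
Given $\e>0$ and $J\ge1$, there are $\delta>0$ and $C$ for which the following holds. Let $1\le k<K$, $s\in[0,d]$, $0\le n_0\le T$, $t>0$ and $0<r\le1$. Let $\Ac$ be an event determined by $x^1,\dots,x^k$, the $1$-jets of the maps along their orbits, and the maps $f_n$ with $T-n_0<n\le T$. Let $\mathcal E$ be the event that
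\begin{itemize}
\item[(i)] $|y_T-x^1_T|<r$;
\item[(ii)] $\min_i|y_n-x^i_n|\le\delta$ for $T-n_0\le n<T$; and
\item[(iii)] $\phi^s(D_{y_{T-n}}f_{T-n,T})\ge e^{3\e n}/t$ for $n_0\le n\le T$.
\end{itemize}
Then
\[
\P(\Ac\cap\mathcal E)\le Ct\,r^{s-2\e}\,\P(\Ac)+Cr^J .
\]
\end{prop}

From this we will deduce the first of the next two statements. The second is proved by covering arguments.

\begin{prop}\label{lower}
$\underline D_q\ge D_q$.
\end{prop}

\begin{prop}\label{upper}
$\overline D_q\le D_q$.
\end{prop}

\begin{proof}[Proof of the Main Theorem and Corollary A]
The theorem is the combination of Lemmas \ref{harnack} and \ref{zero} with Propositions \ref{lower} and \ref{upper}.

For $q>1$, \eqref{jensen} gives $D_q\le D_{KY}$. If $0<s<D_{KY}$, then $\chi(s)>0$. Applying Lemma \ref{small} at the two integers next to $s$ and using convexity, we get $P_q(s)<0$ for $q$ near $1$. Thus $D_q\to D_{KY}$.

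For $s\le1$ we have $\phi^s=\sigma_1^s$, so $P_q(s)$ depends only on $(q-1)s$. If $D_{q_0}\le1$ and $q\ge q_0$, then $(q_0-1)D_{q_0}/(q-1)$ is therefore the zero of $P_q$.
\end{proof}

\section{Proof of the Main Proposition}

\subsection{Points that shadow a finite set}

Write $|g|_\ell=\max_{1\le i\le\ell}\|D^ig\|_\infty$ and $I^j=(0,1)^j$. We use the following form of Yomdin's theorem \cite{Yo,Gr,Bu}.

\begin{thm}[Yomdin, Gromov]\label{yomdin}
Let $g:I^j\to\R^m$ be $C^\ell$ with $|g|_\ell<\infty$, and let $B$ be a closed ball of radius $\rho$. Then $g^{-1}B$ is covered by the images of at most $C(\ell,j,m)(1+|g|_\ell/\rho)^{j/\ell}$ maps $\psi:I^j\to I^j$ of class $C^\ell$, each satisfying $|g\circ\psi|_\ell\le\rho$.
\end{thm}

The next lemma replaces the ellipsoid in the heuristic. Integrals of this kind over Bowen balls also appear in Kozlovski's formula for entropy \cite{Ko}.

\begin{lem}\label{volume}
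Given $\e>0$ and $J\ge1$, there are $\delta>0$, $C$, and functions $\Theta_n$ of $f_1,\dots,f_n$ with $\E\Theta_n^J\le Ce^{\e Jn}$, such that the following holds. Let $X_0,\dots,X_{n-1}\subset M$ have at most $K$ points each, let $B$ be a ball of radius $r\le1$, and put
\[
E=\{y:\ \dist(f^iy,X_i)\le\delta\text{ for }0\le i<n,\ \ f^ny\in B\}.
\]
Then $\int_E\phi^s(D_yf^n)\,dy\le\Theta_nr^{s-\e}$ for all $s\in[0,d]$.
\end{lem}

\begin{proof}
By H\"older's inequality it suffices to treat integers $s=j$, for which $\phi^j(A)=\|\wedge^jA\|$. The cases $j=0$ and $n=0$ are trivial. We choose $\ell$, $N$ and $\delta$ at the end. Write $n=aN+a'$ with $1\le a'\le N$.

Call $\kappa:I^j\to M$ \emph{small} if $|\kappa|_\ell\le\delta$. Extend maps of $M$ to $\R^m$ using a tubular neighborhood and a cutoff. If $\kappa$ is small, the chain rule gives
\[
|f^N\circ\kappa|_\ell\le C_\ell\,\delta\,\big(\Gamma_1\cdots\Gamma_N+\delta\|f^N\|_{C^\ell}\big).
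\]
Apply Theorem \ref{yomdin} to the $\delta$-balls about the points of $X_N$. The part of $f^N\circ\kappa$ inside these balls is then parametrized by at most
\[
L_1=KC_\ell\big(\Gamma_1\cdots\Gamma_N+\delta\|f^N\|_{C^\ell}\big)^{d/\ell}
\]
small maps. Repeat this for the remaining full blocks, obtaining i.i.d.\ factors $L_1,\dots,L_a$. For the last $a'$ steps, apply the theorem to $B$ instead.

Thus $\kappa^{-1}E$ is covered by the images of at most
\[
C\,L_1\cdots L_a\,\big(1+\|f_{aN,n}\|_{C^\ell}\big)^{d/\ell}\,r^{-d/\ell}
\]
maps $\psi$ with $|f^n\circ\kappa\circ\psi|_\ell\le r$. Each $f^n\circ\kappa\circ\psi$ has $j$-dimensional Jacobian at most $r^j$. By the area formula, $\int_{\kappa^{-1}E}\operatorname{Jac}(f^n\circ\kappa)$ is at most $r^j$ times the number above.

Now cover $M$ by finitely many charts $I^d\to M$ with $|\cdot|_\ell\le\delta$ and boundedly invertible derivatives. In such a chart, $\|\wedge^jDf^n\|$ is at most $C_\delta$ times the sum of the Jacobians along the coordinate $j$-planes, and these planes are small. Fubini's theorem gives
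\[
\int_E\phi^j(D_yf^n)\,dy\le\Theta_nr^{j-d/\ell},\qquad
\Theta_n=C\,L_1\cdots L_a\big(1+\|f_{aN,n}\|_{C^\ell}\big)^{d/\ell}.
\]

It remains to fix the constants. Take $\ell$ so large that $d/\ell\le\e$ and $\E\Gamma_1^{Jd/\ell}\le e^{\e J/3}$. Then take $N$ with $KC_\ell\le e^{\e N/3}$. By dominated convergence, $\E L_1^J\le e^{\e JN}$ for small $\delta$. Independence and (H1) now give the bound on $\E\Theta_n^J$.
\end{proof}

\subsection{Integrating out one particle}

\begin{proof}[Proof of Proposition \ref{main}]
We may assume $\e\le1$. Apply Lemma \ref{volume} with $J'=J/\e$ in place of $J$. Let $X_n=\{x^1_n,\dots,x^k_n\}$, and say that $y$ is \emph{isolated} at time $n$ if $\dist(y_n,X_n)>\delta$.

Let $E_n$ be the set of $z\in M$ such that
\begin{gather*}
\dist(f_{T-n,i}\,z,X_i)\le\delta\quad(T-n\le i<T),\\
|f_{T-n,T}\,z-x^1_T|<r,\qquad \phi^s(D_zf_{T-n,T})\ge e^{3\e n}/t .
\end{gather*}
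With $\Theta_n$ evaluated on $f_{T-n+1},\dots,f_T$, Lemma \ref{volume} gives
\begin{equation}\label{En}
\Leb(E_n)\le t\,e^{-3\e n}\,\Theta_n\,r^{s-\e}.
\end{equation}

Consider the last time before $T$ at which $y$ is isolated, if there is one. On $\mathcal E$, one of the following events $\mathcal E_n$, $n_0\le n\le T$, must occur. For $n<T$, $\mathcal E_n$ is the event that $y$ is isolated at time $T-n-1$ and $y_{T-n}\in E_n$. For $n=T$, it is the event $y\in E_T$.

For $n<T$, condition on the following data:
\begin{itemize}
\item[--] all the initial points;
\item[--] all the maps except $f_{T-n}$;
\item[--] the $1$-jets of $f_{T-n}$ at the points of $X_{T-n-1}$.
\end{itemize}
These determine the orbits of the $x^i$ and all the $1$-jets along them. Since $n\ge n_0$, they determine $\Ac$. They also determine $E_n$, $\Theta_n$, and whether $y$ is isolated at time $T-n-1$. If it is, then by (H2)$_K$ the conditional density of $y_{T-n}$ is at most a variable $\Lambda_n$. Set $\Lambda_n=0$ otherwise. Then $\E\Lambda_n^{J'}\le C$, and $\Lambda_n$ is independent of $\Theta_n$, which involves only later maps. For $n=T$, condition on everything except $y$, and put $\Lambda_T=C_0$.

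Splitting according to whether $\Lambda_n\Theta_n\le e^{2\e n}r^{-\e}$, and using \eqref{En} and Markov's inequality, we get
\[
\P(\Ac\cap\mathcal E_n)\le t\,e^{-\e n}r^{s-2\e}\,\P(\Ac)+Ce^{-Jn}r^J .
\]
Summing over $n$ completes the proof.
\end{proof}

\section{Lower bounds for the dimension}

This section proves Proposition \ref{lower}.

\subsection{The case $q>1$}

Fix $0<s<D_q$. By Lemma \ref{zero} we can choose $\e\in(0,s/2)$, as small as we like, with $P_q(s)+3\e p<0$. For a point $x$ with law $\mu$, put
\[
W(x)=\max_{0\le n\le T}\frac{e^{3\e n}}{\phi^s(D_{x_{T-n}}f_{T-n,T})}\ge1 .
\]
This is a function of the $1$-jets along the orbit of $x$. By stationarity,
\begin{equation}\label{W}
\E W^p\le\sum_{n\ge0}e^{3\e np}\int h_n\,d\mu\le C\qquad\text{uniformly in }T.
\end{equation}

Let $\rho=r^{s-2\e}$. For $t=1,2,4,\dots$ with $t\le1/\rho$, let $\nu_t$ be the image under $f^T$ of the restriction of $\mu$ to $\{t\le W<2t\}$. Put $\pi_t=\E\nu_t(M)$, so that $\pi_t\le Ct^{-p}$ by \eqref{W}.

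The quantity $\E\int\nu_t(B(x,r))^{K-1}d\nu_t(x)$ is the probability that $K$ independent particles all satisfy $t\le W<2t$ and end within distance $r$ of the first. Remove $K-1$ of them in turn, using Proposition \ref{main} with $n_0=0$ and $J=d(K-1)$. Since $t\rho\le1$, this gives
\[
\E\int\nu_t(B(x,r))^{K-1}\,d\nu_t(x)\le C(t\rho)^{K-1}\pi_t+Cr^{d(K-1)} .
\]
As $p\le K-1$, we may apply H\"older's inequality for the measure $d\nu_t\,d\P$, whose mass is $\pi_t$. Together with \eqref{balls}, it yields
\[
\E S_q(\nu_t,r)\le C(t\rho)^p\pi_t+Cr^{dp}\le C\rho^p .
\]

The remainder $\nu_\infty=f^T_*\mu-\sum_t\nu_t$ comes from points with $W>1/\rho$. Hence $\E S_q(\nu_\infty,r)\le\E\nu_\infty(M)\le C\rho^p$, again by \eqref{W}. There are $O(1+|\log r|)$ values of $t$, so Minkowski's inequality gives
\[
\E S_q(f^T_*\mu,r)\le C(1+|\log r|)^q\,r^{(s-2\e)p}
\]
uniformly in $T$. By \eqref{finite}, $\underline D_q\ge s-2\e$. Now let $\e\to0$ and $s\uparrow D_q$. \qed

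\subsection{The case $q<1$}

Here we must bound $Z_q$ from below. Since $S_q$ increases with the measure, it is enough to find a part of $f^T_*\mu$ that is spread over many boxes. Fix $s\in(d-1,D_q)$, so that $P=P_q(s)>0$. Write $A^n=\wedge^{d-1}D_xf^n$.

\medskip\noindent{\it Step 1: good blocks.} Fix $c>0$ with $2^c<e^{P/2}$. Given $x\in M_*$ and a unit vector $\xi\in\wedge^{d-1}T_xM$, call $(f_1,\dots,f_N)$ \emph{good} if it is tame and
\[
\sigma_d(D_xf^N)\le2^{-cN},\qquad |A^N\xi|\ge\eta\|A^N\| .
\]
We claim that there is $\eta\in(0,1)$ such that, for all large $N$ and all $x,\xi$,
\begin{equation}\label{good}
\E[w_N(x);\ \text{good}]\ge1 .
\end{equation}

By Lemma \ref{harnack}, $h_N(x)\ge e^{NP/2}$ for large $N$. Blocks that are not tame contribute at most $1$ to $h_N(x)$. Since $\phi^s=|\det|\,\sigma_d^{s-d}$, blocks with $\sigma_d>2^{-cN}$ contribute at most $2^{cN}\E|\det D_xf^N|^\beta\le C2^{cN}$. The last inequality is Lemma \ref{harnack} for $s=d$, combined with the bound on $\E\int|\det|\,d\mu$.

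For the remaining condition, write $A^N=BA^1$. Let $u$ be a most expanded unit vector of $B$; it depends only on $f_1x$ and $f_2,\dots,f_N$. Let $\xi_1=A^1\xi/|A^1\xi|$. If $|A^N\xi|<\eta\|A^N\|$, then $|\langle\xi_1,u\rangle|\le\eta\Gamma_1^{2d}$. Split according to whether $\Gamma_1>L$. By (H3), such blocks contribute at most
\[
\E[\gamma_1;\Gamma_1>L]\,H_{N-1}+CL^{3d}\eta\int_{M_0}h_{N-1}\,d\Leb .
\]
Choosing $L$ large and then $\eta$ small, independently of $N$, makes this at most $\frac12h_N(x)$ by Lemma \ref{harnack}. This proves \eqref{good}.

\medskip\noindent{\it Step 2: a set of orbits.} Fix $\e\in(0,1)$ with $5\e<\chi(d-1)$. Fix $N$ so large that \eqref{good} holds and $\log_2(2/\eta)\le\e cN/2$. From now on $r$ is sufficiently small, independently of the time $T_0$ introduced next.

Start from $x$ with law $\mu$ and a unit vector $\xi=\xi(x)$ chosen measurably, and run for $T_0$ steps. By Lemma \ref{small}, the Markov property and a union bound, there is $c_0>0$, independent of $T_0$, such that with probability at least $\frac12$
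\begin{equation}\label{past}
|A^{T_0}\xi|\ge c_0e^{3\e l}|A^{T_0-l}\xi|\qquad\text{for all }0\le l\le T_0 .
\end{equation}

Continue in blocks of length $N$, judging each block from the current point and the current direction of $\xi$. Let $F_1,F_2,\dots$ be the derivatives of these blocks along the orbit. Discard the orbit at the first block that is not good. Stop at the first $n$ with $\prod_{i\le n}\sigma_d(F_i)\le r^{1-\e}$. Then $n\le1+\log_2(1/r)/(cN)$, so
\begin{equation}\label{count}
(2/\eta)^n\le Cr^{-\e/2},\qquad r^{C_1}\le\prod_{i\le n}\phi^s(F_i)\le r^{-C_1},\qquad C_1=2db/c .
\end{equation}

By \eqref{good}, the product $\prod_i\phi^s(F_i)^\beta$, set to zero on discarded orbits, is a submartingale. Given the first $T_0$ steps, its expectation at the stopping time is therefore at least $1$. There are $O(|\log r|^2)$ possibilities for $n$ and for the dyadic size of the product. So we can fix $n$ and a power of two $\Phi$ such that the event
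\[
G=\Big\{\eqref{past}\text{ holds, the orbit survives and stops at }n,\ \ \Phi\le\prod_{i\le n}\phi^s(F_i)<2\Phi\Big\}
\]
has probability $\pi\ge r^\e\Phi^{-\beta}$. Put $n_0=nN$ and $T=T_0+n_0$. Let $\nu$ be the image under $f^T$ of the restriction of $\mu$ to the points for which $G$ occurs.

\medskip\noindent{\it Step 3: two particles.} Suppose $G$ occurs for both $x$ and $y$, and $|x_T-y_T|<r$. We check the conditions of Proposition \ref{main} with $k=1$, $J=2C_1+d+2$, and $d-1$ in place of $s$.

Follow the two orbits backward. The blocks are tame, so as long as the distance stays below a constant depending on $N$, the $i$th block multiplies it by at most $2/\sigma_d(F_i)$. Also $\prod_i\sigma_d(F_i)\ge2^{-bN}r^{1-\e}$. By \eqref{count}, the distance therefore stays $O(r^{\e/2})$ during the last $n_0$ steps. This gives (ii).

Next, $\phi^{d-1}=\phi^s\sigma_d^{\,d-1-s}$. Following the vector $\xi$ along the orbit of $y$, we get for $0\le l\le T_0$
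\[
\phi^{d-1}(D_{y_{T_0-l}}f_{T_0-l,T})\ge c_0e^{3\e l}\,\eta^n\,\Phi\,r^{-(1-\e)(s-d+1)} .
\]
So (iii) holds with $t=\Phi^{-1}r^{s-d+1-C_2\e}$, where $C_2$ depends only on $c$.

The event that $G$ occurs for $x$ is an admissible $\Ac$. Our choice of $J$ makes the error term negligible, so Proposition \ref{main} and \eqref{balls} give
\[
\E S_2(\nu,r)\le C\,\Phi^{-1}r^{s-(C_2+2)\e}\,\pi .
\]
By Jensen's inequality for the probability measure $\pi^{-1}d\nu\,d\P$,
\[
\E S_q(f^T_*\mu,r)\ge\E S_q(\nu,r)\ge\pi\big(\pi^{-1}\E S_2(\nu,r)\big)^{-\beta}\ge c'\,r^{-\beta s+(C_2+3)\e}.
\]
Let $T_0\to\infty$ and use \eqref{finite}. Then let $\e\to0$ and $s\uparrow D_q$. \qed

\section{Upper bounds for the dimension}

This section proves Proposition \ref{upper}. We use a covering estimate that goes back to Douady and Oesterl\'e \cite{DO}.

\begin{lem}\label{cover}
Let $g:M\to M$ be $C^2$, $Q\in\Dc_r$ and $x\in Q\cap M$, and let $r'\ge\|g\|_{C^2}r^2$. Then $g(Q\cap M)$ meets at most $C\prod_i\max\{1,\sigma_i(D_xg)\,r/r'\}$ cubes of $\Dc_{r'}$, where $C$ depends only on $M$.
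\end{lem}

Indeed, by Taylor's formula the image lies within $Cr'$ of an ellipsoid with semi-axes $C\sigma_ir$.

For each dyadic cube $Q$ that meets $M_*$, fix a nonrandom point $x_Q\in Q\cap M_*$. The other cubes almost surely carry no $\mu_\omega$-mass. Put $Y(r)=r^{-sp}Z_q(r)$. In both cases we derive a recursion for $Y$ from two facts: $f^N_*\mu_\omega$ has the same law as $\mu_\omega$, and $f^N$ is independent of $\mu_\omega$.

\subsection{The case $q>1$}

There is nothing to prove if $D_q=d$. Otherwise fix $s\in(D_q,d]$, so that $P=P_q(s)>0$, and let $k<s\le k+1$. For large $N$ we have $h_N\ge e^{NP/2}$ on $M_*$.

Blocks with $\sigma_{k+1}(D_xf^N)>\frac12$ contribute at most $2^{dp}$ to $h_N(x)$, since $\phi^s\ge\sigma_{k+1}^s$. Tame blocks have $\sigma_{k+1}\ge2^{-bN}$. In view of \eqref{tame}, each $x\in M_*$ has a nonrandom integer $a(x)\in[1,bN]$ such that
\[
\E[w_N(x);\mathcal B(x)]\ge\frac{e^{NP/2}}{2bN},\qquad
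\mathcal B(x)=\big\{\text{tame},\ 2^{-a(x)-1}<\sigma_{k+1}(D_xf^N)\le2^{-a(x)}\big\}.
\]

Let $r\le2^{-bN}/R$, $Q\in\Dc_r$ and $a=a(x_Q)$. On $\mathcal B(x_Q)$, Lemma \ref{cover} shows that $f^N(Q\cap M)$ meets at most
\[
\mathcal N_Q=C\,2^{as}\phi^s(D_{x_Q}f^N)
\]
cubes of side $2^{-a}r$. By H\"older's inequality, the image of $\mu_\omega|_Q$ has box sum at least $\mu_\omega(Q)^q\mathcal N_Q^{-p}$ at that scale. For $q>1$, $S_q$ is superadditive in the measure. Hence, for each $a$,
\[
Y(2^{-a}r)\ge\frac{c\,e^{NP/2}}{N}\,r^{-sp}\sum_{Q:\,a(x_Q)=a}\E\mu_\omega(Q)^q ,
\]
with $c$ independent of $N$. Sum over $a$, and fix $N$ so large that $c\,e^{NP/2}\ge bN^2$. We obtain
\[
\max_{1\le a\le bN}Y(2^{-a}r)\ge Y(r)\qquad\text{for all small }r .
\]

So $Y$ is bounded below along a sequence of scales tending to $0$ with bounded ratios. Since $Z_q$ is monotone in $r$, it follows that $Z_q(r)\ge c'r^{sp}$ for all $r$. Thus $\overline D_q\le s$, and we let $s\downarrow D_q$. \qed

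\subsection{The case $q<1$}

Suppose $\overline D_q>D_q$, and take $s=\overline D_q\in(d-1,d]$. Then $P_q(s)<0$. By the definition of $\overline D_q$, we have $Y(r)=O(r^{-\eta})$ for every $\eta>0$, and $Y(r)=O(r^\eta)$ for no $\eta>0$. We will contradict the second statement.

Define the random integer $a(x)$ by $2^{-a(x)-1}<\sigma_d(D_xf^N)\le2^{-a(x)}$. Fix $N$, let $r$ be small, and suppose that $\|(f^N)^{\pm1}\|_{C^2}\le r^{-1/10}$. By (H1), the complementary event contributes $O(r)$ to $Y(r)$.

Split $\mu_\omega$ according to the value $a$ of $a(x)$, and split the $a$th part along $\Dc_{2^ar}$. The cubes involved have side $O(r^{9/10})$. If such a cube $Q$ contains a point with $a(x)=a$, then $|a(x_Q)-a|\le1$. By Lemma \ref{cover}, its image meets at most $C2^{as}\phi^s(D_{x_Q}f^N)$ cubes of $\Dc_r$. For $q<1$, $S_q$ is subadditive in the measure, so H\"older's inequality gives
\begin{equation}\label{rec}
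Y(r)\le\sum_{a:\,2^ar\le1}\theta_aY(2^ar)+O(r),\qquad
\theta_a=C\sup_{x\in M_*}\E\big[w_N(x);\,|a(x)-a|\le1\big].
\end{equation}

By Lemma \ref{harnack}, $\theta_a\le Ce^{-cN}$ for some $c>0$. Since $2^{|a(x)|}\le2\Gamma_1\cdots\Gamma_N$, Markov's inequality also gives $\theta_a\le C^N4^{-|a|}$. Use the first bound for $|a|$ up to a large multiple of $N$, and the second beyond that. We find a small $\eta\in(0,1)$ and a large $N$ with $\sum_a\theta_a2^{\eta|a|}\le\frac12$.

For $L\ge1$, let $v_L(r)=\min\{r^{-\eta},Lr^\eta\}$ and $y_L=\sup_rv_L(r)Y(r)$, which is finite. Since $v_L(r)\le2^{\eta|a|}v_L(2^ar)$, the recursion \eqref{rec} yields $y_L\le\frac12y_L+C$, with $C$ independent of $L$. Letting $L\to\infty$ gives $Y(r)=O(r^\eta)$, a contradiction. \qed

\section{Examples}

\subsection{Verification of the hypotheses}

We use a conditional form of Malliavin's criterion for a bounded density.

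\begin{lem}\label{ibp}
Let $Y$ take values in $\R^n$ or $\T^n$, and let $X$ take values in a finite-dimensional manifold. Suppose that
\[
\E[\partial_{y_a}\varphi(Y,X)]=\E[\varphi(Y,X)U_a],\qquad 1\le a\le n,
\]
for all test functions $\varphi$, where $U\in L^{n+1}$. Then the conditional law of $Y$ given $X$ has a density bounded by $C(1+\E[|U|^{n+1}\mid X])$.
\end{lem}

\begin{proof}
Almost surely, the conditional law has distributional gradient equal to $-\E[U\mid X,Y]$ times itself. It therefore has a density $\varrho\in W^{1,1}$. The function $u=\varrho^{1/(n+1)}$ satisfies $\|u\|_{n+1}=1$ and $\|\nabla u\|_{n+1}^{n+1}\le\E[|U|^{n+1}\mid X]$. Apply Morrey's inequality to $u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}]
In both cases, $X$ denotes the collection of $1$-jets of $f_1$ at the points $x^i$.

(a) The maps form a compact family of diffeomorphisms, so (H1) holds. Put $\Psi(z)=\prod_i|z-x^i|^2$ and $V^a=\Psi e_a/\Psi(y)$, a polynomial of degree $2K-2$. Adding a multiple of $V^a$ to $V$ leaves $X$ unchanged and translates $Y=V(y)$ along $e_a$. Integration by parts gives the hypothesis of Lemma \ref{ibp} with $U_a=-\partial_{V^a}\log\varrho$, whose moments are bounded in terms of $\delta$. Since $\Pi$ is a submersion on a compact tubular neighborhood, the density bound passes from $Y$ to $f_1y=\Pi(g(y)+Y)$. This is (H2)$_K$.

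For (H3), note that $(V(x),D_xV)$ has a bounded density. The map taking it to $(f_1x,D_xf_1H)$ is a submersion, uniformly over the compact set of parameters.

(b) For (H1) see \cite{Ku}. Let $Y=f_1y$, and let $x^i_t$ and $y_t$ be the trajectories. Define
\[
\Psi_t(z)=\prod_i\sum_{b=1}^d\sin^2\pi(z-x^i_t)_b,\qquad
V^a_t(z)=\frac{\Psi_t(z)}{\Psi_t(y_t)}\,(D_{y_t}f_{t,1})^{-1}e_a .
\]
This is a trigonometric polynomial of degree at most $K-1$ in each variable. So $V^a_t=\sum_jg^a_j(t)v_j$, with finitely many coefficients that depend linearly on $V^a_t$.

The Malliavin derivative of $f_1z$ in the direction $g^a$ is
\[
\int_0^1D_{f_{0,t}z}f_{t,1}\;V^a_t(f_{0,t}z)\,dt .
\]
It equals $e_a$ at $z=y$, and it vanishes together with its $z$-derivative at each $x^i$. The hypothesis of Lemma \ref{ibp} therefore holds with $U_a$ the Skorokhod integral of $g^a$.

We have $\dist(y_t,x^i_t)\ge c\delta/\|Df_{0,t}^{-1}\|_\infty$. Hence $g^a$ is bounded in every Malliavin--Sobolev space $\mathbb D^{1,J}$, in terms of $\delta$ and $J$. By Meyer's inequality \cite{Nu}, $U_a$ is bounded in every $L^J$. This proves (H2)$_K$.

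Finally, fields of degree one realize every $1$-jet at a point. The induced diffusion on the compact bundle of hyperplanes is thus elliptic, which gives (H3).
\end{proof}

\subsection{Kraichnan flows}

\begin{proof}[Proof of Corollary B]
Proposition \ref{examples}(b) applies for every $K$, and Lebesgue measure is the unique stationary measure. By homogeneity, $D_xf^t$ solves a linear It\^o equation driven by an isotropic matrix Brownian motion. The law of such a process is classical \cite{LJ,BH}. After a change of the time unit, which only multiplies $P_q$ by a constant:
\begin{itemize}
\item[--] $\Sigma_t=\log(\sigma_1\sigma_2)$ is a Brownian motion with mean $-\wp t$ and variance $2\wp t$;
\item[--] $R_t=\log(\sigma_1/\sigma_2)$ is the radial part of an independent standard Brownian motion in the hyperbolic plane.
\end{itemize}
In particular $\lambda_1=(1-2\wp)/4>0$, so the Main Theorem applies for all $q>0$, $q\ne1$.

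By the heat kernel bounds of \cite{DM}, the density of $R_t$ is $e^{-(R-t/2)^2/2t}$ up to polynomial factors. So $\E e^{-uR_t}$ has exponential rate
\[
g(u)=\tfrac12(u^2-u)\quad\text{for }u\le\tfrac12,\qquad g(u)=-\tfrac18\quad\text{for }u\ge\tfrac12 .
\]
Since $\log\phi^s=\frac s2\Sigma+\frac12\min\{s,2-s\}R$, we find, with $z=ps$,
\[
P_q(s)=\frac\wp4(z^2+2z)+g\Big(\frac p2\min\{s,2-s\}\Big).
\]

The positive zero is unique, so it suffices to exhibit one. When $s\ge1$ and the argument of $g$ is at most $\frac12$, the equation $P_q(s)=0$ reads
\[
(1+2\wp)z^2+2(1+2\wp-2p)z+4p^2-4p=0 .
\]
Its larger root is $\zeta(p)$, and this root satisfies both constraints for $-1<p\le p_c$.

Now let $p\ge p_c$ and $z=\zeta(p_c)$. If $\wp\le\frac16$, then $z=2p_c-1\ge1$, the argument of $g$ is at least $\frac12$, and $\frac\wp4(z^2+2z)=\frac18$. If $\wp\ge\frac16$, then $z=p_c\le1$ and $s\le1$, so $P_q(s)=\frac z8\big((1+2\wp)z+4\wp-2\big)$. In both cases $P_q(s)=0$.
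\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{small}]
Write $A^n=\wedge^jD_xf^n$. Then $\|A^n\|=\phi^j(D_xf^n)$, and the top exponent of this cocycle is $\chi(j)$. We use the nonrandom filtration of Furstenberg and Kifer \cite{FK}, \cite[Chapter III]{Ki}. It provides a proper measurable subbundle $V\subset\wedge^jTM$, not depending on $\omega$, with these properties:
\begin{itemize}
\item[--] $V$ is almost surely invariant, and its top exponent is less than $\chi(j)$;
\item[--] over $\mu$-a.e.\ point, each vector outside $V$ almost surely grows at rate $\chi(j)$.
\end{itemize}
Give $F=\wedge^jTM/V$ the quotient norm. Because $V$ grows more slowly, each nonzero vector of $F$ also grows at rate $\chi(j)$. By the ergodic theorem, every stationary measure $\hat\mu$ on the projective bundle of $F$ that projects to $\mu$ satisfies
\begin{equation}\label{fk}
\int\E\log|A^1v|\,d\hat\mu=\chi(j).
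\end{equation}

Let $M'\subset M_*$ be the set of full measure over which $V$ is defined and almost surely invariant. Orbits starting in $M'$ almost surely stay there. If (H3) holds and $j=d-1$, then $V=0$, since the projectivization of a proper subbundle is a null set. In that case we take $M'=M_*$.

We claim that for some $N$, every unit vector $v\in F_x$, $x\in M'$, satisfies
\[
\E\log|A^Nv|\ge N(\chi(j)-\e/2).
\]
If not, choose a counterexample for each $N$, and average the laws of its first $N$ iterates in the projective bundle. By Lemma \ref{doeblin}, the projections of these averages to $M$ converge to $\mu$ in total variation. The fibers are compact. So a subsequence converges when tested against bounded functions that are measurable in $x$ and continuous in $v$. This class is preserved by the transition operator and contains $\E\log|A^1v|$. The limit is therefore stationary and violates \eqref{fk}.

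For this $N$ and small $\alpha>0$, the claim and (H1) give
\[
\E|A^Nv|^{-\alpha}\le1-\alpha N(\chi(j)-\e/2)+C_N\alpha^2\le e^{-\alpha N(\chi(j)-\e)} .
\]
By the Markov property, $\E|A^nv|^{-\alpha}\le Ce^{-n\alpha(\chi(j)-\e)}$ for all $n$. Since $\|A^n\|\ge|A^nv|$, both assertions follow.
\end{proof}

\end{document}
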